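\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Deal}{\mathsf{Deal}}
\newcommand{\Agree}{\mathsf{Agree}}
\newcommand{\Average}{\mathsf{Average}}
\newcommand{\Correct}{\mathsf{Correct}}
\newcommand{\Sum}{\mathsf{Sum}}
\newcommand{\bits}{\mathsf{b}}
\newcommand{\rounds}{\mathsf{r}}

\begin{document}
\sloppy
\title{Error-Free Byzantine Agreement with Optimal Resilience in Constant Expected Rounds and $O(n\ell+nt)$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}
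\maketitle

\begin{abstract}
In Byzantine agreement (BA), $n$ processors, at most $t$ of them dishonest, must settle on a common $\ell$-bit message. Deterministic protocols such as Chen's COOL combine the optimal resilience $n\ge 3t+1$ with nearly optimal communication, but they need at least $t+1$ rounds. Randomized protocols over private channels, beginning with that of Feldman and Micali, need only a constant expected number of rounds. The best of them sends $O(n\ell+n^3\log^2 n)$ bits, against a lower bound of $\Omega(n\ell+n^2)$ for $t=\Theta(n)$.

We close this gap. For all $n\ge 3t+1$ and all $\ell$ we construct an error-free BA protocol, called CUBE, with $O(1)$ expected rounds and $O(n\ell+nt)$ expected bits. It uses private channels and private coins, but no setup, no cryptographic assumption and no erasure of memory. The adversary is computationally unbounded, rushing and strongly adaptive. The same bounds hold for Byzantine broadcast. The construction has two new parts. The first is a constant-round protocol, built on tensor Reed--Solomon codes, that reaches almost-everywhere agreement against an adaptive adversary at subquadratic cost. The second is a way to run this protocol on constant-size committees with no loss of resilience.
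\end{abstract}

\section{Introduction}

Byzantine agreement (BA) asks $n$ processors, each holding an $\ell$-bit message, to choose one message although up to $t$ of them behave arbitrarily \cite{PSL}. In Byzantine broadcast (BB) only a designated leader holds a message \cite{LSP}. A protocol is \emph{error free} if termination, consistency and validity hold in every execution. Protocols are compared by three quantities:
\begin{itemize}
\item the resilience, which at best is $n\ge 3t+1$ \cite{PSL};
\item the number of rounds $\rounds$, which in the worst case is at least $t+1$ \cite{FL};
\item the number of bits $\bits$, for which the known lower bound is $\Omega(n\ell+nt)$ \cite{DR,FH}.
\end{itemize}

Chen \cite{Chen} set out to optimize all three at once. His protocol COOL has optimal resilience and sends $O(n\ell+nt\log t)$ bits in $O(t)$ rounds. That number of rounds is asymptotically optimal for deterministic protocols. The bound $t+1$ does not, however, limit the \emph{expected} number of rounds. Feldman and Micali \cite{FM} showed in 1988 that, over private channels, a constant expected number suffices at optimal resilience.

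The price has been communication. For $t=\Theta(n)$, the protocols of \cite{FM,KK} send $O(n^2\ell+n^6\log n)$ bits in expectation. Abraham, Asharov, Patil and Patra \cite{AAPP} reduced this to $O(n\ell+n^4\log n)$, and Asharov and Chandramouli \cite{AC} to $O(n\ell+n^3\log^2 n)$. For short messages this is still more than a factor $n$ above the lower bound. The known subcubic protocols that are fast, need no setup and tolerate adaptive corruption all give up something else. King and Saia \cite{KS} allow errors, and use polylogarithmically many rounds and $t\le(1/3-\epsilon)n$. Mizrahi and Wattenhofer \cite{MW}, who work in the harder asynchronous model, use logarithmic time and $t\le(1/4-\epsilon)n$.

\begin{table}[t]
\centering\small
\caption{BA without setup or cryptographic assumptions, for $t=\Theta(n)$. Costs of randomized protocols are expectations.}
\label{tb:comp}
\renewcommand{\arraystretch}{1.2}
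\begin{tabular}{|c|c|c|c|c|}
\hline
Protocol & resilience & bits & rounds & never errs\\ \hline
COOL \cite{Chen} & $t<n/3$ & $O(n\ell+n^2\log n)$ & $O(n)$ & yes\\
\cite{FM,KK} & $t<n/3$ & $O(n^2\ell+n^6\log n)$ & $O(1)$ & yes\\
\cite{AAPP} & $t<n/3$ & $O(n\ell+n^4\log n)$ & $O(1)$ & yes\\
\cite{AC} & $t<n/3$ & $O(n\ell+n^3\log^2 n)$ & $O(1)$ & yes\\
\cite{KS}, $\ell=1$ & $t\le(1/3-\epsilon)n$ & $\tilde O(n^{1.5})$ & $\mathrm{polylog}\,n$ & no\\
\cite{MW}, $\ell=1$, asynchronous & $t\le(1/4-\epsilon)n$ & $\tilde O(n^{2.5})$ & $O(\log n)$ & yes\\ \hline
CUBE & $t<n/3$ & $O(n\ell+n^2)$ & $O(1)$ & yes\\ \hline
\end{tabular}
\end{table}

We show that no such trade-off is necessary. Our protocol, CUBE, is error free, has resilience $n\ge3t+1$, takes $O(1)$ expected rounds and sends $O(n\ell+nt)$ expected bits (see Table~\ref{tb:comp}). Thus agreement on one bit costs, up to a constant factor, the same time and communication as one round in which every processor sends one bit to every other. The constants are very large, and the result concerns asymptotic limits.

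The protocols of \cite{FM,KK,AAPP,AC} let each of $n$ dealers verifiably share secrets with the whole network, at a cost of at least $n^2$ bits per dealer. In CUBE no processor deals to the whole network. Secret randomness is merged in a constant number of levels, by operations on the lines of a high-dimensional grid. Each line is operated by a committee. Forming committees normally lowers the resilience to $(1/3-\epsilon)n$. We avoid this loss by keeping two grids, arranged so that an adversary that overwhelms one has too few corruptions left for the other.

Several components come from earlier work. The reduction from messages to bits is COOL \cite{Chen}. A simplified analysis of it appears in \cite{AAC}, small-alphabet codes were used in such reductions in \cite{MW2}, and we claim no novelty for this part. Election by tickets that are sums of secrets is due to \cite{FM}. A tournament in which secrets are reshared to growing groups appears in \cite{KS}, and Vandermonde extraction in \cite{DN}. Committees acting as virtual processors go back to Bracha \cite{Bracha}; see also \cite{DIKNS}. Inside committees we use the broadcast method of Fitzi and Maurer \cite{FiMa}, replicated secret sharing \cite{Maurer}, and a form of dispute control \cite{BH}. The outer loop follows the phase-king method \cite{BGP}, with a deterministic fallback in the spirit of \cite{GP}.

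Section~\ref{sec:model} gives the model and Section~\ref{sec:main} the results. Section~\ref{sec:tools} explains the obstacles and collects the tools. Section~\ref{sec:cube} describes CUBE and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:bb} treats broadcast, and Section~\ref{sec:concl} concludes. We write $[m]=\{1,\dots,m\}$, and $\dist$ is relative Hamming distance. Logarithms are to base $2$.

\section{System models}\label{sec:model}

The network is synchronous. Each pair of processors is joined by a private authenticated channel, and each processor has private random coins. We assume $1\le t<n/3$. Processor $i$ starts with $w_i\in\{0,1\}^\ell$ and outputs an $\ell$-bit message or a default value $\phi$. BA requires that all honest processors output and halt (\emph{termination}), that their outputs are equal (\emph{consistency}), and that the output is $w$ whenever all of them started with $w$ (\emph{validity}). In BB, validity means that the output is the leader's message whenever the leader is honest.

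The adversary has unbounded computing power and knows the inputs. It may corrupt processors at any moment, up to $t$ in total, and it learns the entire history of each one. Within a round it may read the messages addressed to dishonest processors, then corrupt more processors, and then replace the messages that these sent in the same round. We take the adversary to be deterministic, without loss of generality.

The adversary does not see the coins of honest processors or the messages between them. This is the model of \cite{FM}; in \cite{Chen} the adversary sees all states. Some secrecy is necessary, since an adaptive adversary that sees everything can force $\Omega(t/\sqrt{n\log n})$ expected rounds \cite{BB}. We use secrecy only to bound the expected cost, never for correctness.

We let $\bits$ count the bits sent by processors while they are honest, and $\rounds$ the rounds until the last honest processor halts. Messages have prescribed formats. A scheduled message that is missing or malformed is replaced by a fixed default. Ties are broken by a fixed rule.

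\section{Main results}\label{sec:main}

\begin{theorem}[BA problem]\label{thm:ba}
For all $t\ge1$, $n\ge3t+1$ and $\ell\ge1$, CUBE is an error-free BA protocol that satisfies
\[
\E[\rounds]=O(1),\qquad \E[\bits]=O(n\ell+nt)
\]
for all inputs and adversaries. More precisely, there are an absolute constant $C$ and a random variable $R\le t+3$ such that
\[
\rounds\le CR,\qquad \bits\le C(n\ell+nt+Rt^2),\qquad \Pr[R>j]\le C2^{-j}\quad\text{for all }j\ge0 .
\]
\end{theorem}

\begin{theorem}[BB problem]\label{thm:bb}
For the same parameters there is an error-free BB protocol with the same bounds.
\end{theorem}

\begin{remark}[Optimality]
The argument of \cite{DR} also bounds the expected cost of a randomized error-free protocol. For each $w$ fix a fault-free execution $e_w$ with common input $w$ whose bit and round counts are at most three times their expectations. Such an execution exists by Markov's inequality. For $w\ne w'$ and any processor $i$, the executions $e_w$ and $e_{w'}$ must differ on more than $t$ links of $i$. Otherwise the processors at the other ends of these links could act towards $i$ as in $e_w$ and towards the rest as in $e_{w'}$, and consistency would fail with positive probability. Hence $\E[\bits]=\Omega(nt)$ for some input.

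Moreover, the $2^\ell$ transcripts at $i$ are distinct. In $O(1)$ rounds a transcript of $\beta$ bits has a description of length $O(\beta+n)$, so $\E[\bits]\ge\Omega(n\ell)-O(n^2)$ for some input. For $t=\Theta(n)$ both theorems are therefore optimal in all three measures. For smaller $t$ the same holds under the usual convention that silence and timing carry no information. Against our adversary $\Omega(t^2)$ bits are needed even if a small error probability is allowed \cite{ACD}.
\end{remark}

\section{Coding for randomized BA: obstacles and tools}\label{sec:tools}

\subsection{What goes wrong below cubic cost}

\emph{1) Small groups get corrupted.} A random choice that few processors know or control is of no use against an adaptive adversary. The deciding randomness must combine $\Omega(n)$ contributions, and it must stay hidden until every candidate is fixed. We merge secrets $q=n^{\Omega(1)}$ at a time, so that a constant number of levels suffices. Each merge needs agreement on which contributions are well formed, and that agreement is obtained from the level below.

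\emph{2) Cheap codes leak.} Tensor codes can be tested and corrected line by line, but a few well-placed positions can reveal a chosen linear function of a codeword. We therefore protect no particular secret. We only count the dimensions that remain hidden, and we apply a deterministic extractor at the end.

\emph{3) Sampling loses resilience.} When $n=3t+1$, about half of all large random committees are more than one-third dishonest. Almost all have an honest majority, which is enough if the committee has a broadcast channel. Such a channel can be supplied by any list of \emph{witnesses} of which fewer than one third are dishonest. The whole network is such a list, but it is affordable only for the committees of a small set $Z$. If the adversary corrupts too much of $Z$, the dishonest fraction outside $Z$ falls below $1/3$ by a polynomially small margin. That margin lets us sample short witness lists there.

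\subsection{Tensor Reed--Solomon codes}

Fix $L=17$ and $\theta=8^{-L}$. Let $q\ge16$ be a multiple of $4$, and put
\[
d=q/4,\qquad h=\lceil3\log q\rceil,\qquad \F=GF(2^{qh}).
\]
Using a basis over $GF(2)$, we view $\sigma\in\F$ as $q$ blocks $\sigma[1],\dots,\sigma[q]$ of $h$ bits. We identify $[q]$ with $q$ distinct nonzero elements of $\F$.

Let $\Cc_k$ be the space of functions $[q]^k\to\F$ given by polynomials of degree less than $d$ in each variable, with $\Cc_0=\F$. It is the $k$-th tensor power of $\Cc_1$, and its relative distance is at least $(3/4)^k$. Restriction to $[d]^k$ is an isomorphism from $\Cc_k$ onto $\F^{d^k}$.

The \emph{score} of $u\in\F^q$ is $\min\{\dist(u,\Cc_1),1/4\}$. For $w:[q]^k\to\F$, let $\rho(w)$ be the mean score of $w$ over all axis-parallel lines. Clearly $\rho(w)\le\dist(w,\Cc_k)$. For a converse we use two published theorems.
\begin{itemize}
\item \emph{Polishchuk and Spielman \cite{PS}.} Let $w_1,w_2:[q]^2\to\F$, where every row of $w_1$ and every column of $w_2$ is a polynomial of degree at most $d'$. If $\dist(w_1,w_2)<\alpha^2$ and $q>2\alpha q+2d'$, where $\alpha>0$, then some polynomial of degree at most $d'$ in each variable is within distance $2\alpha^2$ of both.
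\item \emph{Viderman \cite{Vid}.} Let $\Cc$ be a linear code of relative distance $\Delta$, and let $k\ge3$. For every word $w$, the mean distance from $\Cc^{\otimes(k-1)}$ of the restriction of $w$ to a random axis-parallel hyperplane is at least $\frac{\Delta^k}{2k^2}\dist(w,\Cc^{\otimes k})$.
\end{itemize}

\begin{lemma}\label{lm:test}
There is an absolute constant $\gamma\in(0,\theta]$ such that, for $1\le k\le L$, $\rho(w)\le5\gamma$ implies $\dist(w,\Cc_k)<\theta$.
\end{lemma}
\begin{proof}
Let $\bar\rho\le4\rho(w)$ be the mean distance of the lines of $w$ from $\Cc_1$. It suffices to show $\dist(w,\Cc_k)=O(\bar\rho)$. This is trivial for $k=1$. For $k=2$, obtain $w_1$ and $w_2$ by replacing each row, respectively each column, with a nearest codeword. Then $\dist(w,w_1)$ and $\dist(w_1,w_2)$ are at most $2\bar\rho$. If $\bar\rho<1/32$, the first theorem gives $\dist(w,\Cc_2)\le6\bar\rho$. Otherwise $\dist(w,\Cc_2)\le1\le32\bar\rho$. For $k\ge3$ use the second theorem and induction, since a random line of a random hyperplane is a random line.
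\end{proof}

The next lemma is the standard fact that the inner product is an affine extractor.

\begin{lemma}\label{lm:ip}
If $(a,b)$ is uniform on an affine subspace of $\F^\nu\times\F^\nu$ of dimension at least $\nu+2$, then $\langle a,b\rangle$ is within statistical distance $1/|\F|$ of uniform.
\end{lemma}
\begin{proof}
Let the subspace be $z_0+V$, and let $\chi$ be a nontrivial additive character of $\F$. The indicator of the subspace at $z$ is the mean of $\chi(\langle\xi,z-z_0\rangle)$ over $\xi\in V^\perp$. For each $\xi$, summing over $a$ first shows that $\sum_{a,b}\chi(\langle a,b\rangle+\langle\xi,(a,b)\rangle)$ has modulus $|\F|^\nu$. Hence $|\E\,\chi(\langle a,b\rangle)|\le|\F|^\nu/|V|\le|\F|^{-2}$. By Fourier inversion every value has probability within $|\F|^{-2}$ of $1/|\F|$.
\end{proof}

\subsection{Samplers}

Lists may contain repetitions, and fractions of a list count multiplicity.

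\begin{lemma}\label{lm:sampler}
Let $P$ be a finite set, $M\ge|P|$, $0<\delta',g<1$ and $s\ge1/(\delta'g^2)$. There are $M$ lists of $s$ members of $P$ such that, for every $B\subseteq P$, fewer than $\delta'M$ lists have a fraction at least $|B|/|P|+g$ of their entries in $B$.
\end{lemma}
\begin{proof}
Choose all entries independently and uniformly. For a fixed $B$, Hoeffding's inequality shows that a list reaches the stated fraction with probability at most $\exp(-2/\delta')$. A union bound over $B$ and over sets of at least $\delta'M$ lists gives failure probability at most $2^{|P|}2^M\exp(-2M)<1$.
\end{proof}

\section{CUBE: a constant-round coded agreement protocol}\label{sec:cube}

Put $N=3t+1$ and call processors $1,\dots,N$ the \emph{core}. CUBE has three phases. Phase~2 calls a program on a grid, which is given in Section~\ref{sec:grid} and implemented in Section~\ref{sec:boxes}. All codes and lists below are fixed parts of the protocol and are known to the adversary.

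\subsection{Phase 1: reduce messages to votes}

Let $\Sigma=\{0,1\}^\kappa$ with $\kappa=\lceil9(\ell+N)/N\rceil$. Fix a code $\Enc:\{0,1\}^\ell\to\Sigma^N$ in which distinct codewords agree in fewer than $N/9$ positions. A greedy choice gives one, because each chosen word excludes at most $2^N|\Sigma|^{8N/9}$ words and $|\Sigma|^{N/9}2^{-N}\ge2^\ell$. Each core processor $i$ acts as follows.

\emph{1) Compare symbols.} It sends $(\Enc_i(w_i),\Enc_j(w_i))$ to each core processor $j$, including itself. It \emph{matches} $j$ if the two symbols received from $j$ agree with $\Enc(w_i)$ in positions $i$ and $j$.

\emph{2) Claim levels.} Every core processor is deemed to claim level $0$. For $r=1,2,3$ in turn, $i$ claims level $r$ to the core if it claimed level $r-1$ and matches at least $N-t$ processors that claimed level $r-1$ to it.

\emph{3) Vote and relay.} Its vote is $1$ if at least $2t+1$ processors claimed level $3$ to it, and $0$ otherwise. Among the position-$i$ symbols received in Step~1 from processors claiming level $3$, it sends a most frequent one to all $n$ processors.

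\subsection{Phase 2: agree on a vote}

Each core processor holds a bit, initially its vote. A \emph{graded vote} takes two rounds in the core. First everyone sends its bit to everyone. Then a processor that received $2t+1$ copies of one bit echoes that bit, and the others echo ``none''. Each processor takes the more frequently echoed bit as its new bit. It is \emph{firm} if that bit was echoed at least $2t+1$ times.

Iteration $j=1,2,\dots$ has three steps.

\emph{1) First grid.} Hold a graded vote. A firm processor that has not yet decided \emph{decides} its bit. Then run Grid~1 on the current bits. Processors that are not firm adopt its result.

\emph{2) Second grid.} Hold a graded vote and run Grid~2. Processors that are not firm adopt its result.

\emph{3) King.} Hold a graded vote. Processor $j$ sends its bit to the core, and processors that are not firm adopt it.

A processor that decides in iteration $j$ halts after the first graded vote of iteration $j+1$. If $N$ is below a constant $N_0$, the grid runs are omitted.

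\subsection{Phase 3: output}

A core processor announces its decision to all $n$ processors as soon as it decides. A processor outside the core decides a bit once $t+1$ core processors have announced that bit, and it then outputs and halts. On decision $0$ the output is $\phi$. On decision $1$ it is the message whose codeword agrees with at least $2t+1$ of the symbols relayed in Phase~1.

\subsection{The grid program}\label{sec:grid}

The grid is $[q]^L$. A \emph{line of direction $i$} is obtained by fixing all coordinates but the $i$-th. A \emph{$k$-cube} is obtained by fixing coordinates $k+1,\dots,L$, and we identify it with $[q]^k$. For $k\ge1$, the \emph{children} $Q_1,\dots,Q_q$ of a $k$-cube $Q$ are the $(k-1)$-cubes obtained by also fixing coordinate $k$. We write the points of $Q$ as $(y,z)$ with $y\in[q]^{k-1}$ and $z\in[q]$.

Each point stores \emph{public data}, which we make no attempt to hide, and \emph{registers}, which are elements of $\F$ and are written once. An \emph{array} has one register at each point of a cube. There are two kinds of steps.

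In a \emph{local step}, a point draws a uniformly random register, or forms a linear combination of its registers with coefficients computed from its public data, or \emph{opens} a register by copying it into its public data, or computes on its public data.

In a \emph{line step} of direction $i$, the points of each line of that direction supply inputs to a function, and each receives its own part of the result. The function is one of the following.
\begin{itemize}
\item Any function from public data to public data.
\item A fixed linear map from registers to new registers.
\item \emph{Decoding} of a word $u\in\F^q$ of registers. The new registers hold the nearest word of $\Cc_1$ if $\dist(u,\Cc_1)\le1/4$, and hold $u$ otherwise. Each point also receives the score of $u$ as public data.
\end{itemize}
Operations on different arrays or numbers are done in parallel. A procedure with subscript $k$ runs on all $k$-cubes at once and uses only directions $1,\dots,k$.

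We use three \emph{sweeps}. Each makes one line step in each of the directions $1,\dots,k$, in this order.
\begin{itemize}
\item $\Average_k$ replaces public numbers in $[0,1]$ by their mean on the line. The numbers are rationals with prescribed denominators $q^{O(1)}$.
\item $\Correct_k$ decodes an array.
\item $\Sum_k$ acts on public field elements. On each line it finds the unique polynomial $g$ of degree less than $2d$ within distance $1/4$ of the word, taking $g=0$ if there is none. It gives every point the value $\sum_{z\in[d]}g(z)$.
\end{itemize}

The program consists of three mutually recursive procedures. $\Gen_k$ produces $2d$ random arrays on each $k$-cube. $\Deal_k$ spreads the arrays of each child over the whole cube. $\Agree_k$ takes a public string $v(x)$ at each point $x$ and tries to select one of them. In $\Gen_0$ each point draws $2d$ registers, and in $\Agree_0$ each point outputs its input. Now let $k\ge1$.

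\medskip\noindent\textbf{Procedure $\Deal_k$.}
\begin{enumerate}
\item Run $\Gen_{k-1}$. Let $f_{j,0},\dots,f_{j,2d-1}$ be its output on $Q_j$.
\item By a line step of direction $k$, form for every $j\in[q]$ the \emph{raw} arrays
\begin{equation}\label{eq:extend}
a_j(y,z)=\sum_{e=0}^{d-1}f_{j,e}(y)z^e,\qquad b_j(y,z)=\sum_{e=0}^{d-1}f_{j,d+e}(y)z^e .
\end{equation}
\item Decode each raw array separately in each of the $k$ directions, and use only the scores. Each point takes the mean of its $k$ scores, and $\Average_k$ turns these means into an \emph{estimate} for that array. Point $x$ lets $A(x)$ be the set of $j$ for which the estimates of both $a_j$ and $b_j$ are at most $2\gamma$. It defines $A'(x)$ in the same way with $4\gamma$.
\item Apply $\Correct_k$ to each raw array, giving the \emph{corrected} arrays $\bar a_j,\bar b_j$.
\end{enumerate}

\noindent\textbf{Procedure $\Agree_k$.}
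\begin{enumerate}
\item Run $\Deal_k$.
\item Run $\Agree_{k-1}$ on the inputs $(v(x),A(x))$, with $A(x)$ written as $q$ bits.
\item By a line step of direction $k$, each point $(y,z)$ learns the output of $(y,i)$ for every $i$, as its copy of \emph{proposal $i$}. Apply $\Average_k$ to every bit of every proposal. Point $x$ \emph{admits} $i$ if all the averages for proposal $i$ lie in $[0,\frac14]\cup[\frac34,1]$, and the pair $(v_i,S_i)$ obtained by rounding them satisfies $|S_i|>q/2$ and $S_i\subseteq A'(x)$.
\item Open the corrected arrays from Step~1. For each $j$, apply $\Sum_k$ to the products $\bar a_j(x)\bar b_j(x)$, and call the result $\sigma_j$.
\item Each point gives every admitted $i$ the \emph{ticket} $\bigoplus_{j\in S_i}\sigma_j[i]$. It outputs the $v_i$ with the smallest ticket, or its own input if it admitted nothing.
\end{enumerate}

\noindent\textbf{Procedure $\Gen_k$.}
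\begin{enumerate}
\item Run $\Deal_k$.
\item Run $\Agree_k$ on the inputs $A(x)$. This call makes its own fresh call of $\Deal_k$.
\item A point $x$ that obtained the set $S$ uses the corrected arrays from Step~1 to form the output registers
\[
\sum_{j\in S}j^e\,\bar a_j(x),\qquad \sum_{j\in S}j^e\,\bar b_j(x),\qquad 0\le e<d .
\]
\end{enumerate}

The grid program is $\Agree_L$ on one-bit inputs.

\begin{remark}\label{rk:gridcost}
Since $L$ is constant, the program is a fixed sequence of $O(1)$ steps, and every input to $\Agree_k$ has $O(q)$ bits. In one step a point handles $O(q)$ field elements and $O(q^2)$ numbers of $O(\log q)$ bits. The whole program therefore handles $O(q^{L+3})=O(q^{20})$ bits.
\end{remark}

\subsection{Running the grid on processors}\label{sec:boxes}

Each line is operated by a \emph{box}. A box has a \emph{committee}, which is a list of $c$ core processors called \emph{seats}, and a list $W$ of core processors called \emph{witnesses}. Here $c$ is a constant. The box is \emph{sound} as long as more than half of its seats and more than two thirds of its witnesses are honest. Conditional actions below are padded with idle rounds, so the schedule is fixed.

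\emph{1) Agreement inside a box.} To \emph{weakly broadcast} a value, a seat sends it to the witnesses, who forward it to all seats. A seat accepts a value forwarded by more than two thirds of the witnesses, and otherwise accepts nothing.

To \emph{agree}, the seats repeat the following with each seat in turn as king. Every seat weakly broadcasts its value. It then weakly broadcasts, as its echo, a value that it accepted from more than $c/2$ seats, or ``none''. It adopts the most frequent accepted echo other than ``none'', if there is one, and it is firm if it accepted this echo from more than $c/2$ seats. The king then sends its value to all seats, and those that are not firm adopt it.

To \emph{broadcast}, a seat sends its value to all seats and they agree. For a \emph{public transfer} from box $X$ to box $X'$, every seat of $X$ sends the value to every seat of $X'$. Each of these takes the most frequent value, and they agree.

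\emph{2) Values held by quorums.} A \emph{quorum} is a set of more than $c/2$ seats of one box. Each box keeps a list of \emph{exposed} quorums. The list starts empty and is kept from one run to the next. A value is \emph{held} by $T$ if all honest seats of $T$ have the same copy of it. If $T$ is exposed, we require this of all honest seats of the box, and all of them perform the computations of $T$. There are three operations.
\begin{itemize}
\item \emph{Draw a value in $T$.} The first seat of $T$ sends a uniform element of $\F$ to the seats of $T$. They forward it to each other, and each broadcasts whether it has seen two different values. If one says so, or if $T$ is exposed, the first seat broadcasts the element and the broadcast value is used.
\item \emph{Reveal a value held by $T$.} Nothing is needed if $T$ is exposed. Otherwise each seat of $T$ broadcasts its copy. If the copies differ, the box adds $T$ to its list and \emph{breaks}: it stays silent for the rest of this run.
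\item \emph{Copy a value from $T$ in $X$ to $T'$ in $X'$.} Every seat of $T$ sends it to every seat of $T'$. The latter forward all they received to each other, and each broadcasts whether it has seen two different values. Box $X'$ \emph{complains} if one says so or if $T'$ is exposed. It tells $X$ whether it complains by a public transfer. On a complaint, $X$ reveals the value and publicly transfers it to $X'$. If $X'$ complained, it uses the transferred value. Otherwise each seat of $T'$ uses the only value it has seen.
\end{itemize}

\emph{3) Registers.} A box stores a register as $z=\sum_Tz_T$, where $z_T$ is held by the quorum $T$. Drawing, linear combination and opening are done component by component, opening by means of revealing. A public constant is added to the component of the full committee.

To move $z$ from $X$ to $X'$, each quorum $T$ of $X$ splits its component as $z_T=\sum_{T'}z_{T,T'}$, over the quorums $T'$ of $X'$. It draws every term except the one indexed by the full committee of $X'$, which it computes. Each $z_{T,T'}$ is copied to $T'$, whose new component is $\sum_Tz_{T,T'}$.

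\emph{4) Steps and runs.} The data of a point are stored in the box of its direction-$1$ line. In a line step, the inputs are moved to the box of the line, processed there, and the results are moved back. To decode $u$, the box computes the syndrome of $u$ with respect to $\Cc_1$ and opens it. The syndrome determines the score and, if $\dist(u,\Cc_1)\le1/4$, the error vector, which is then subtracted as a public constant.

A \emph{run} begins with each direction-$1$ box agreeing on a bit, starting from the Phase~2 bits of its seats. This bit is the input of its $q$ points. Then $\Agree_L$ is executed. Finally, the seats of each direction-$1$ box announce to the core the majority of the outputs of its points. Each core processor takes the majority within each box and then the majority over the boxes. This is its \emph{result}.

\emph{5) The two grids.} Let $\delta$ and $q_0$ be the constants of Lemma~\ref{lm:run} below. They do not depend on $c$. Put
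\[
\delta'=\delta/(3L),\qquad c=\lceil100/\delta'\rceil,\qquad m=\lceil N^{3/4}\rceil,\qquad Z=[m].
\]
Grid~1 has population $P=Z$, and Grid~2 has population $P=[N]\setminus Z$. In each grid, $q$ is the least multiple of $4$ with $q^{16}\ge|P|$, so there are $M=Lq^{16}=\Theta(|P|)$ boxes. The committees are given by Lemma~\ref{lm:sampler} on $P$ with $g=1/10$.

In Grid~1, every witness list is the whole core. In Grid~2, the witness lists are given by Lemma~\ref{lm:sampler} on $P$ with $g=m/(15N)$, so they have length $O(N^{1/2})$. We choose $N_0$ so that $q\ge q_0$ in both grids whenever $N\ge N_0$.

\subsection{Provable performance of CUBE}

The next two lemmas are proved in Section~\ref{sec:analysis}.

\begin{lemma}\label{lm:phase1}
If some honest core processor votes $1$, there is a message $w$ such that, at every honest processor, $\Enc(w)$ is the only codeword that agrees with at least $2t+1$ relayed symbols. If all honest core processors have the same input, they all vote $1$ and $w$ is that input.
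\end{lemma}

\begin{lemma}\label{lm:phase2}
In every execution the honest core processors decide the same bit, and this bit is the vote of one of them. They halt within $R\le t+3$ iterations, where $\Pr[R>j]=O(2^{-j})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ba}]
By Lemma~\ref{lm:phase2}, at least $2t+1$ core processors announce the common decision and at most $t$ announce the other bit. Hence all honest processors decide alike. If the decision is $0$, they all output $\phi$. If it is $1$, some honest core processor voted $1$, so they all output the message $w$ of Lemma~\ref{lm:phase1}. Validity follows from the second part of that lemma.

Phases~1 and~3 take $O(1)$ rounds and $O(nN\kappa)=O(n\ell+nt)$ bits. Since $c$ is constant, each box operation takes $O(1)$ rounds and costs $O(|W|)$ bits per bit handled, whatever the adversary does. By Remark~\ref{rk:gridcost}, the grid program costs $O(|P|^{5/4}|W|)$ bits. This is $O(N^{31/16})$ for Grid~1 and $O(N^{7/4})$ for Grid~2. The graded votes and the announcements of the boxes cost $O(N^2)$. An iteration therefore takes $O(1)$ rounds and $O(t^2)$ bits, and Lemma~\ref{lm:phase2} gives the stated bounds.
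\end{proof}

\section{Analysis of the termination, consistency and validity of CUBE}\label{sec:analysis}

We first treat Phase~1. We then show that the boxes give the grid two properties (Lemma~\ref{lm:emulate}), analyze the grid program from these properties alone (Lemmas~\ref{lm:sweep}--\ref{lm:run}), and finish with Phase~2.

\subsection{Proof of Lemma~\ref{lm:phase1}}

Let $\Hc$ be the set of honest core processors, and let $\Hc_r$ be those that claim level $r$. We have $|\Hc|\ge2t+1$, so $|\Hc|>2N/3$ and $t<|\Hc|/2$. Hence, for $r\ge1$, every member of $\Hc_r$ matches more than $|\Hc|/2$ members of $\Hc_{r-1}$.

For a message $u$ let $M_u=\{j\in\Hc:\Enc_j(w_j)=\Enc_j(u)\}$. If $u$ is the input of a member of $\Hc_1$, then $|M_u|>|\Hc|/2$. The sets of distinct messages share fewer than $N/9$ elements. Three distinct inputs in $\Hc_1$ would thus give $|\Hc|>3|\Hc|/2-N/3$, that is, $|\Hc|<2N/3$. So $\Hc_1$ has at most two inputs.

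Suppose it has two, $u$ and $u'$, named so that at most $|\Hc|/2$ members of $\Hc$ hold $u$. Let $G$ be the set of positions where their codewords agree. A member of $\Hc_2$ that holds $u$ must match a holder of $u'$, so it lies in $G$. If a member of $\Hc_3$ held $u$, then all its matches in $\Hc_2$ would lie in $G$, whichever input they held. This is impossible because $|G|<N/9<|\Hc|/2$. In every case, then, the members of $\Hc_3$ share one input $w$.

If an honest processor votes $1$, then $|\Hc_3|\ge t+1$. Every $i\in\Hc$ then relays $\Enc_i(w)$. Thus $\Enc(w)$ agrees with at least $2t+1$ relayed symbols, and any other codeword agrees with fewer than $t+N/9<2t+1$. If all inputs in $\Hc$ are equal, then $\Hc_3=\Hc$, which gives the second statement. \qed

\subsection{Faults on the grid}

Fix a run, and condition on the entire execution before it. A \emph{time} $\tau$ is a moment before, between or after the steps of the grid program. The last time comes after the announcement. A box is \emph{intact} at $\tau$ if it is still sound and has not broken in this run. A point is \emph{clean} if all $L$ boxes through it are intact, and \emph{dirty} otherwise. The set $D_\tau$ of dirty points grows with $\tau$.

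The \emph{record} $\Rc_\tau$ consists of everything the adversary has seen up to $\tau$ and, for each time up to $\tau$, the set of intact boxes together with their public data.

A \emph{shift} at time $\tau$ assigns an element of $\F$ to every register created so far, subject to three rules.
\begin{enumerate}
\item[(S1)] It is zero on opened registers and on all registers of points in $D_\tau$.
\item[(S2)] For every linear combination at a clean point and every linear map on a line, the output shifts are the same linear function of the input shifts.
\item[(S3)] For every decoding on a line, the input shifts form a word of $\Cc_1$ and the outputs have the same shifts.
\end{enumerate}
The shifts form a vector space that is determined by $\Rc_\tau$.

\begin{lemma}\label{lm:emulate}
Agreement and broadcast are correct in every sound box, and a box breaks at most $2^c$ times while it is sound. The following also hold at every time $\tau$.
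\begin{enumerate}
\item[(P1)] Clean points have performed their linear combinations, openings and public computations correctly. For every past line step and every line that contains a clean point, the clean points received the correct results for some input vector that agrees with the true inputs at the clean points.
\item[(P2)] Conditioned on $\Rc_\tau$, the joint distribution of the registers of the clean points is unchanged by adding any shift.
\end{enumerate}
\end{lemma}
\begin{proof}
Throughout, ``honest'' and ``intact'' refer to time $\tau$.

\emph{Agreement.} Consider a sound box. All honest seats accept a weak broadcast by an honest seat. No two honest seats accept different values from one weak broadcast, because two sets of more than two thirds of the witnesses share an honest witness. Two majorities of seats intersect, so the honest echoes contain at most one value $v$ other than ``none''.

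Suppose an honest seat is firm, having accepted its value from $\alpha$ honest and $\beta$ dishonest seats. Let $f<c/2$ be the number of dishonest seats. Then $\alpha>f-\beta\ge0$, so the value is $v$. Every honest seat accepts $v$ at least $\alpha$ times and any other value at most $f-\beta$ times, so it adopts $v$. Hence the honest seats are unanimous after the turn of an honest king. Unanimous seats stay firm on their value. This proves agreement and broadcast. It follows that a public transfer into an intact box gives its honest seats a common value, which is the right one if the sender is also intact.

\emph{Property (P1).} In an intact box, every drawn or copied value is held by its quorum, whatever the other boxes do. Indeed, either the value comes from a broadcast or a public transfer, or each honest seat of the quorum saw a single value and forwarded it to the others. Every quorum contains an honest seat. So a reveal that does not break the box returns the held value, and a copy between intact boxes preserves the value. This gives (P1). Each break exposes a new quorum, so there are at most $2^c$ breaks.

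\emph{Property (P2).} For an intact box $X$, let $T_X$ be the set of its honest seats. It is a quorum. It has never been exposed, since its seats always have equal copies.

Fix a value of $\Rc_\tau$ and a shift. Extend the shift to the working registers of the line boxes: a moved register has the same shift at both ends, and syndromes have shift $0$. This is consistent with the computations in the boxes by (S2) and (S3). If a box is not intact, all points of its line are dirty. So every register that it stores, sends or receives has shift $0$.

Now alter the coins. For each random register of an intact box $X$, add its shift to the element drawn in $T_X$. For each move between intact boxes $X$ and $X'$, add the shift of the moved register to $z_{T_X,T_{X'}}$ if this term is drawn. If it is the computed term, it changes by that amount automatically.

By induction over the rounds, the new execution differs from the old one only in the values $z_{T_X}$ and $z_{T_X,T_{X'}}$, each of which changes by the shift of its register. To see this, note that these values are sent only among honest seats. They belong to quorums that are entirely honest and not exposed, so they cause no complaint and no fallback broadcast. They are revealed only when their register is opened, and then the shift is $0$. Thus the adversary sees the same data, makes the same corruptions and sends the same messages. The record is unchanged.

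The alteration is a translation of the coins that depends only on the record and the shift. The opposite shift undoes it. It therefore permutes the equally likely coin sequences that produce this record, which proves (P2).
\end{proof}

Write $\mu$ for density in the grid and $\mu_Q$ for density in a cube $Q$. Put $\eta=\gamma/(3L)$. Given $D=D_\tau$, let $J^0=D$. Let $J^i$ be the union of $J^{i-1}$ and all lines of direction $i$ that have more than $\eta q$ points in $J^{i-1}$. Put $J_\tau=J^L$, and call the points outside $J_\tau$ \emph{healthy}. The set $J_\tau$ grows with $\tau$, and
\begin{equation}\label{eq:sick}
\mu(J_\tau)\le(1+1/\eta)^L\mu(D_\tau).
\end{equation}
An array on a $k$-cube is \emph{coherent} if it agrees with a word of $\Cc_k$ at all healthy points. A coherent array stays coherent. We omit $\tau$ when it is clear.

\subsection{Lemma~\ref{lm:sweep} and its proof: the sweeps}

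\begin{lemma}\label{lm:sweep}
Let $x$ be a point of a $k$-cube $Q$ that is healthy at some time after the sweep in question. With cleanness taken at that time, the following hold.
\begin{enumerate}
\item[(a)] $\mu_Q(D)\le L\eta$. If the inputs of $\Average_k$ agree at clean points with $u:Q\to[0,1]$, the output at $x$ is within $L\eta$ of the mean of $u$.
\item[(b)] Suppose the inputs of $\Correct_k$ agree with $f\in\Cc_k$ at all clean points outside a set $E$ with $\mu_Q(E)<\theta$. Then the output at $x$ is $f(x)$.
\item[(c)] Suppose the inputs of $\Sum_k$ agree in the same sense with a polynomial $g$ of degree less than $2d$ in each variable. Then the output at $x$ is $\sum_{y\in[d]^k}g(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\in Q$ let $Q^i(p)$ be the $i$-cube that contains $p$. The line of direction $i$ through $p$ meets each child of $Q^i(p)$ once. If $p\notin J^i$, at most $\eta q$ points of this line lie in $J^{i-1}$. By induction on $i$, for $p\notin J^i$ the dirty density of $Q^i(p)$ is at most $i\eta$. By the same induction and (P1), the number at $p$ after step $i$ is within $i\eta$ of the mean of $u$ on $Q^i(p)$. This proves (a).

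For (b) let $f_i=f$ for all $i$. For (c) let $f_i$ be $g$ with its first $i$ variables summed over $[d]$. We claim that the value at $p$ after step $i$ is $f_i(p)$ whenever $p\notin J^i$ and $E$ has density less than $8^{-i}$ in $Q^i(p)$.

For $i=0$ this is the hypothesis. For $i\ge1$, fewer than $q/8$ children of $Q^i(p)$ have $E$-density at least $8^{-(i-1)}$. By induction and (P1), the word processed on the line through $p$ differs from $f_{i-1}$ in at most $q/8+\eta q\le q/4$ places. It is therefore decoded to the restriction of $f_{i-1}$, which proves the claim. Now take $i=k$ and use $\theta\le8^{-k}$.
\end{proof}

\subsection{Lemma~\ref{lm:deal} and its proof: accepted arrays are coherent}

\begin{lemma}\label{lm:deal}
Let $x,x'$ be healthy points of a $k$-cube $Q$ at the end of $\Deal_k$.
\begin{enumerate}
\item[(a)] $A(x)\subseteq A'(x')$.
\item[(b)] If $j\in A'(x)$, then $\bar a_j$ and $\bar b_j$ are coherent.
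\item[(c)] If the outputs of $\Gen_{k-1}$ on $Q_j$ are coherent and $\mu_{Q_j}(J)+\mu_Q(J)\le\gamma$, then $j\in A(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be a raw array with its dirty entries replaced by $0$. Let $u$ be the mean of the $k$ scores at each clean point, and $0$ at dirty points. By (P1), a score received by a clean point differs from the score of $w$ on that line by at most the dirty fraction of the line. Hence the mean of $u$ is within $2\mu_Q(D)$ of $\rho(w)$. By Lemma~\ref{lm:sweep}(a), the estimate of every healthy point is within $3L\eta=\gamma$ of $\rho(w)$. This gives (a).

If $j\in A'(x)$, both raw arrays of $j$ have $\rho(w)\le5\gamma$. Lemma~\ref{lm:test} and Lemma~\ref{lm:sweep}(b) give (b).

In case (c), equation \eqref{eq:extend} shows that $w$ agrees with a word of $\Cc_k$ at every clean $(y,z)$ for which $(y,j)$ is healthy. So $\rho(w)\le\dist(w,\Cc_k)\le\gamma$, and the estimates are at most $2\gamma$.
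\end{proof}

\subsection{Lemma~\ref{lm:loss} and its proof: counting hidden dimensions}

Fix a call of a procedure with subscript $k$, a $k$-cube $Q$, and a time $\tau$ at or after the end of the call. A \emph{shift of the call in $Q$} is an assignment to the registers created by the call that vanishes outside $Q$ and obeys (S1)--(S3) for the steps of the call, with dirty set $D_\tau$. We define two vector spaces, both determined by $\Rc_\tau$.
\begin{itemize}
\item For $\Gen_k$, the space $U_\tau(Q)\subseteq\Cc_k^{2d}$ consists of the tuples of codewords that some shift of the call in $Q$ assigns to the output arrays.
\item For $\Deal_k$, the space $V_\tau(Q,j)\subseteq\Cc_k^2$ consists of the pairs that vanish on $J_\tau$ and that some shift of the call in $Q$ assigns to $(\bar a_j,\bar b_j)$, while assigning $0$ to the other corrected arrays.
\end{itemize}
The \emph{loss} $\lambda$ of such a space is its codimension divided by the dimension of the ambient space.

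\begin{lemma}\label{lm:loss}
\begin{enumerate}
\item[(a)] In $\Deal_k$ we have $\lambda(V_\tau(Q,j))\le\lambda(U_\tau(Q_j))+4^k\mu_Q(J_\tau)$, where $U_\tau$ refers to the call in Step~1.
\item[(b)] Suppose that in $\Gen_k$ all points of $Q$ that are healthy at $\tau$ obtained the same set $S$, and $|S|>q/2$. Then $\lambda(U_\tau(Q))\le\frac2q\sum_{j\in[q]}\lambda(V_\tau(Q,j))$, where $V_\tau$ refers to the call in Step~1.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The map \eqref{eq:extend} is an isomorphism from $\Cc_{k-1}^{2d}$ to $\Cc_k^2$. Let $u$ lie in the image of $U_\tau(Q_j)$ and vanish on $J_\tau\cap Q$. Take a corresponding shift of $\Gen_{k-1}$ in $Q_j$. Extend it by assigning $u$ to $(a_j,b_j)$ and to all arrays decoded from them, and $0$ to everything else. Rule (S1) holds because $D_\tau\subseteq J_\tau$. Rule (S2) holds by construction. Rule (S3) holds because the lines of a word of $\Cc_k$ lie in $\Cc_1$. So $u\in V_\tau(Q,j)$. Vanishing on $J_\tau\cap Q$ imposes at most $2q^k\mu_Q(J_\tau)$ linear conditions, and $\dim\Cc_k^2=2q^k/4^k$.

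(b) Let $S'$ consist of the $d$ members of $S$ with the smallest losses. Choose any $u_j\in V_\tau(Q,j)$ for $j\in S'$, and add the corresponding shifts. Assign $0$ to the registers created in Step~2, and assign $(\sum_{j\in S'}j^eu_j)_{0\le e<d}$ to the outputs. Rule (S2) holds at healthy points, because they all use $S$. It holds at the other points whatever set they use, because all these inputs and outputs have shift $0$ there.

The Vandermonde matrix $(j^e)_{j\in S',\,0\le e<d}$ is invertible. Hence $\dim U_\tau(Q)\ge\sum_{j\in S'}\dim V_\tau(Q,j)$. So $\lambda(U_\tau(Q))$ is at most the mean loss over $S'$. This is at most the mean over $S$, which is at most twice the mean over $[q]$.
\end{proof}

\subsection{Lemma~\ref{lm:induct} and its proof: agreement on the grid}

For now let $\delta>0$ be arbitrary, and put $\varepsilon=\delta+1/q$. The run is \emph{within budget} at $\tau$ if $\mu(D_\tau)\le\delta$. For a nonnegative random variable $\xi$ put
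\[
\E_\tau[\xi]=\E\bigl[\xi\cdot\mathbf 1\{\mu(D_\tau)\le\delta\}\bigr].
\]
For fixed $\xi$ this does not increase with $\tau$. By \eqref{eq:sick}, $\E_\tau[\mu(J_\tau)]=O(\varepsilon)$. In this subsection the implied constants depend only on $L$ and $\gamma$.

Let $Y$ be a set of points. A call of $\Agree_k$ \emph{succeeds on $Q$ avoiding $Y$} if there is $x_0\in Q\setminus Y$ such that every point of $Q$ that is healthy at the end of the call outputs $v(x_0)$.

\begin{lemma}\label{lm:induct}
The following hold for $0\le k\le L$.
\begin{enumerate}
\item[(G$_k$)] Let $\tau$ be any time at or after the end of a call of $\Gen_k$. The fraction of $k$-cubes with an incoherent output, and the mean of $\lambda(U_\tau(Q))$ over the $k$-cubes, both have $\E_\tau$-expectation $O(\varepsilon)$.
\item[(A$_k$)] Let a call of $\Agree_k$ start at $\tau_0$ and end at $\tau$. Let $Y\supseteq J_{\tau_0}$ be determined by $\Rc_{\tau_0}$. The fraction of $k$-cubes on which the call does not succeed avoiding $Y$ has $\E_\tau$-expectation $O(\E_{\tau_0}[\mu(Y)]+\varepsilon)$.
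\end{enumerate}
\end{lemma}
\begin{proof}
For $k=0$, every output of $\Gen_0$ is coherent, every clean point has loss $0$, and $\Agree_0$ succeeds at every point outside $Y$. Let $k\ge1$ and assume both statements for $k-1$.

\emph{Step (a): bounds for $\Deal_k$.} Consider any call of $\Deal_k$, ending at $\tau_1$. Let $Y_1$ consist of $J_{\tau_1}$ and the healthy points with $|A(x)|\le q/2$. By (G$_{k-1}$) and Markov's inequality, the fraction of pairs $(Q,j)$ that violate the hypothesis of Lemma~\ref{lm:deal}(c) has $\E_{\tau_1}$-expectation $O(\varepsilon)$. A healthy point lies in $Y_1$ only if at least half of the pairs of its cube violate it. Together with Lemma~\ref{lm:loss}(a) and (G$_{k-1}$), this gives
\begin{equation}\label{eq:dealbounds}
\E_{\tau_1}[\mu(Y_1)]=O(\varepsilon),\qquad
\E_{\tau'}\Bigl[\operatorname*{mean}_{Q,j}\lambda(V_{\tau'}(Q,j))\Bigr]=O(\varepsilon)\quad\text{for all }\tau'\ge\tau_1 .
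\end{equation}

\emph{Step (b): good children and regular cubes.} Consider a call of $\Agree_k$. Let $\tau_1$ and $Y_1$ belong to its Step~1. Let $\tau_2$ be the end of its Step~3, just before the corrected arrays are opened. Unless we say otherwise, ``healthy'' now refers to $\tau_2$.

Call a child $Q_i$ \emph{good} if the call in Step~2 succeeds on it avoiding $Y\cup Y_1$, and $\mu_{Q_i}(J_{\tau_2})\le1/16$. Call $j$ \emph{hidden} in $Q$ if $\lambda(V_{\tau_2}(Q,j))\le1/4$. Call $Q$ \emph{regular} if $\mu_Q(J_{\tau_2})<\theta$ and at least $q/2$ indices are hidden in $Q$. These notions are determined by $\Rc_{\tau_2}$. By (A$_{k-1}$), \eqref{eq:dealbounds} and Markov's inequality, the fraction of children that are not good and the fraction of cubes that are not regular both have $\E_{\tau_2}$-expectation
\begin{equation}\label{eq:goodregular}
O(\E_{\tau_0}[\mu(Y)]+\varepsilon).
\end{equation}
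In Steps (c)--(e) we fix $\Rc_{\tau_2}$ and a regular cube $Q$.

\emph{Step (c): the proposals are fixed.} Let $I$ be the set of indices admitted by at least one healthy point of $Q$. By Lemma~\ref{lm:sweep}(a), the averages at two healthy points differ by at most $2L\eta<1/2$. So all healthy points that admit $i$ obtain the same pair $(v_i,S_i)$.

Let $I^*$ be the set of indices of good children, and let $i\in I^*$. There is $x_0\in Q_i\setminus(Y\cup Y_1)$ such that every clean $(y,z)$ with $(y,i)$ healthy has $(v(x_0),A(x_0))$ as its copy of proposal $i$. These points make up all but a fraction $1/16+\theta\le1/8$ of $Q$. The averages at healthy points are therefore within $1/8+L\eta\le1/4$ of the bits of this pair. Since $x_0\notin Y_1$, we have $|A(x_0)|>q/2$, and Lemma~\ref{lm:deal}(a) gives $A(x_0)\subseteq A'(x)$ for every healthy $x\in Q$. Thus every healthy point of $Q$ admits $i$, and $v_i=v(x_0)$. In particular $I^*\subseteq I$.

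\emph{Step (d): the tickets are fixed.} Let $B$ be the union of the sets $A'(x)$ over the healthy $x\in Q$. Then $S_i\subseteq B$ for $i\in I$. For $j\in B$, Lemma~\ref{lm:deal}(b) gives words $\hat a_j,\hat b_j\in\Cc_k$ that agree with $\bar a_j,\bar b_j$ at the healthy points. They are unique because $\theta<(3/4)^k$. Put
\[
\hat\sigma_j=\sum_{y\in[d]^k}\hat a_j(y)\hat b_j(y)\quad(j\in B),\qquad
\pi_i=\bigoplus_{j\in S_i}\hat\sigma_j[i]\quad(i\in I).
\]
These values are fixed at time $\tau_2$. Apply Lemma~\ref{lm:sweep}(c) at the end of the call, with $g=\hat a_j\hat b_j$ and $E=J_{\tau_2}\cap Q$. It shows that every point that is still healthy then obtains $\sigma_j=\hat\sigma_j$ for all $j\in B$, whatever the adversary does after $\tau_2$.

Each such point therefore minimizes $\pi_i$ over a set that lies between $I^*$ and $I$. So the call succeeds on $Q$ avoiding $Y$ whenever the $\pi_i$ with $i\in I$ are distinct and the smallest has its index in $I^*$.

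\emph{Step (e): the tickets are nearly uniform.} The corrected arrays of Step~1 are not used between $\tau_1$ and $\tau_2$. Hence a shift of that call of $\Deal_k$, extended by $0$ to all other registers, is a shift at time $\tau_2$. By (P2), the distribution of $(\hat a_j,\hat b_j)_{j\in B}$ is unchanged when an element of $V_{\tau_2}(Q,j)$ is added to the $j$-th pair. It is therefore a mixture of distributions of the following form: the pairs with hidden $j$ are independent and uniform on cosets of their spaces $V_{\tau_2}(Q,j)$, and the other pairs are constant. Fix one such distribution.

With $\nu=d^k\ge4$, each of these cosets has dimension at least $3\nu/2\ge\nu+2$. By Lemma~\ref{lm:ip}, the $\hat\sigma_j$ with hidden $j\in B$ are jointly within distance $q/|\F|\le1/q$ of uniform.

Suppose they were exactly uniform. Each $S_i$ contains a hidden index, because $|S_i|>q/2$, and different tickets use different blocks. So the $\pi_i$ would be independent and uniform. They would be distinct except with probability $q^22^{-h}\le1/q$, and the position of their minimum would then be uniform in $I$. Consequently the event at the end of Step~(d) fails with probability at most
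\[
1-|I^*|/q+2/q .
\]
We average this over the cubes and over the records that are within budget at $\tau_2$, and count every cube that is not regular as a failure. By \eqref{eq:goodregular} and $\E_\tau\le\E_{\tau_2}$, this proves (A$_k$).

\emph{Step (f): the procedure $\Gen_k$.} Let $Y_1$ belong to its Step~1, and apply (A$_k$) to its Step~2 with $Y=Y_1$. By \eqref{eq:dealbounds}, the fraction of cubes without success has $\E_\tau$-expectation $O(\varepsilon)$. On any other cube, all healthy points use one set $S=A(x_0)$ with $x_0\notin Y_1$. The outputs there are coherent by Lemma~\ref{lm:deal}(a),(b), and Lemma~\ref{lm:loss}(b) applies. A loss is never more than $1$, so \eqref{eq:dealbounds} gives (G$_k$).
\end{proof}

Call a run \emph{decisive} if all honest core processors obtain the same result, and this result is the input bit agreed by a box that was sound when it agreed.

\begin{lemma}\label{lm:run}
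There are absolute constants $\delta>0$ and $q_0$ such that the following holds for $q\ge q_0$. Conditioned on any earlier execution, the probability that a run ends within budget and is not decisive is at most $1/8$.
\end{lemma}
\begin{proof}
Apply (A$_L$) to the only $L$-cube, with $Y=J_{\tau_0}$. The probability of ending within budget without success is $O(\delta+1/q)$. Choose $\delta$ and $q_0\ge16$ so that this is at most $1/8$ and $(1+1/\eta)^L\delta<1/4$.

Suppose the call succeeds and the run is within budget after the announcement. Then $\mu(J)<1/4$, so more than half of the direction-$1$ lines have a strict majority of healthy points. The boxes of these lines are intact, and their honest seats announce $v(x_0)$. Every honest core processor therefore obtains $v(x_0)$. The point $x_0$ was clean at $\tau_0$, so the run is decisive.
\end{proof}

\subsection{Lemma~\ref{lm:two} and its proof: one of the two grids is sound}

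\begin{lemma}\label{lm:two}
For every set $\Fc\subseteq[N]$ of at most $t$ dishonest processors, one of the two grids has at most a fraction $2\delta'$ of unsound boxes.
\end{lemma}
\begin{proof}
Suppose $|\Fc\cap Z|\le2m/5$. By Lemma~\ref{lm:sampler}, all but a fraction $\delta'$ of the committees of Grid~1 have dishonest fraction less than $2/5+1/10=1/2$. Every witness list of Grid~1 has dishonest fraction at most $t/N<1/3$.

Otherwise the dishonest fraction of the population of Grid~2 is less than
\[
\frac{N/3-2m/5}{N-m}=\frac13-\frac{m}{15(N-m)}\le\frac13-\frac{m}{15N}.
\]
By Lemma~\ref{lm:sampler}, all but a fraction $\delta'$ of its witness lists have dishonest fraction less than $1/3$. All but a fraction $\delta'$ of its committees have an honest majority.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:phase2}}

A graded vote has two properties. First, if the honest processors enter with the same bit, they all leave firm with that bit. Second, if one honest processor is firm, all of them leave with its bit. The first is clear. For the second, two sets of $2t+1$ core processors share an honest member, so the honest processors echo at most one bit $v$. A firm processor has received at least $t+1$ honest echoes. Everyone thus receives at least $t+1$ echoes of $v$ and at most $t$ of the other bit. Both properties hold with ``honest'' taken at any time after the vote.

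\emph{Correctness.} Let $R_0$ be the first iteration at whose end the currently honest core processors hold the same bit. The first decision by a currently honest processor makes them unanimous, and unanimity persists while all of them are running. So none of them decides before iteration $R_0$, and none halts before the first graded vote of iteration $R_0+1$ is over. By then all of them have decided the common bit. They halt by iteration $R=R_0+2$.

If all honest votes are equal, that vote is decided in the first iteration. So the decision is always the vote of an honest processor. One of the processors $1,\dots,t+1$ is never corrupted, and its king step creates unanimity by the second property. Hence $R_0\le t+1$ in every execution.

\emph{The number of iterations.} For $N<N_0$ the tail bound follows from $R\le t+3$. Let $N\ge N_0$. A decisive run creates unanimity. Indeed, if no honest processor is firm, they all adopt the result. If one is firm with $v$, they all hold $v$, so every sound box agrees on the input $v$ and the result is $v$.

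Suppose $R_0>j$. Then none of the first $2j$ runs is decisive. Apply Lemma~\ref{lm:two} to the core processors that are dishonest at the end of iteration $j$, and consider the grid that it provides. At least $(1-2\delta')M$ of its $M$ boxes have been sound throughout, and each of these has broken at most $2^c$ times. So there are at most $j_0=\lceil2^c/\delta'\rceil$ runs in which more than $\delta'M$ of them break.

In each other run of this grid, at most $3\delta'M$ boxes are not intact. Each makes $q$ points dirty, and $M=Lq^{L-1}$. Hence $\mu(D)\le3L\delta'=\delta$, and the run ends within budget.

Thus at least $j-j_0$ of the first $2j$ runs begin in an iteration no later than $R_0$, end within budget, and are not decisive. By Lemma~\ref{lm:run}, each run has these three properties with probability at most $1/8$, given everything before it. A union bound over the sets of runs gives
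\[
\Pr[R_0>j]\le2^{2j}\,8^{-(j-j_0)}=8^{j_0}2^{-j}.
\]
Since $j_0$ is an absolute constant and $R=R_0+2$, the lemma follows. \qed

\section{The extension of CUBE to the Byzantine broadcast problem}\label{sec:bb}

The leader sends its message to every processor, and the processors run CUBE on what they received. If the leader is honest, all honest inputs equal its message, so validity of BA gives validity of BB. Consistency and termination are inherited. The extra step takes one round and at most $n\ell$ bits. This proves Theorem~\ref{thm:bb}.

\section{Conclusion}\label{sec:concl}

Over private synchronous channels, error-free agreement and broadcast can have resilience $n\ge3t+1$, a constant expected number of rounds and $O(n\ell+nt)$ expected bits at the same time. No setup or cryptographic assumption is needed. Two questions remain. One is to reach these bounds with practical constants. The other is whether they hold in asynchronous networks, where our method does not apply directly because a processor cannot safely wait for both grids.

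\end{document}
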